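\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage[all]{xy}
\setenumerate{label=\upshape{(\roman*)},leftmargin=*}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{p}[theorem]{}
\numberwithin{equation}{theorem}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
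\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\MS}{\mathrm{MS}}
\newcommand{\HZ}{\mathrm{H}\mathbb{Z}}
\newcommand{\Sch}{\mathrm{Sch}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\Syn}{\mathrm{Syn}}
\newcommand{\Nyg}{\mathcal{N}}
\newcommand{\dual}{\mathrm{dual}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\cdh}{\mathrm{cdh}}
\newcommand{\mot}{\mathrm{mot}}
\newcommand{\TC}{\mathrm{TC}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\LSym}{LSym}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\colim}{colim}

\title{Motives over singular schemes and a Serre--Tate theorem}
\author{Claude}
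\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that deforming a dualizable non-$\A^1$-invariant motive along a nilpotent thickening is equivalent to deforming its Hodge-filtered de Rham realization in characteristic zero, and its prismatic $F$-gauge when $p$ is nilpotent.
More generally, the fibers of these realization functors satisfy cdh descent.
As an application, the motive of every ordinary variety has a canonical lift to the truncated Witt vectors.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Homotopy invariant motives do not see nilpotent functions, so they have no infinitesimal deformations.
The motivic spectra of Annala and Iwasa \cite{AI}, developed further with Hoyois in \cite{AHI,AHI2}, do see them, as they must in order to represent $K$-theory.
This paper determines what is seen.
The answer is Hodge theory in characteristic zero and $p$-adic Hodge theory when $p$ is nilpotent, and the same answer describes the effect of singularities.

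\subsection{Deformations of motives}

The theorem of Serre and Tate identifies the deformations of an abelian scheme with those of its $p$-divisible group \cite{Ka}.
Our first result is the corresponding statement for motives of arbitrary weight.
Let $\MS_S$ be the $\infty$-category of Nisnevich motivic spectra over $S$, as in \cite{AHI2}.
We work in two settings.
\begin{itemize}[leftmargin=2.2em]
\item[$(0)$] $S$ is a noetherian $\Q$-scheme of finite Krull dimension and $\cC(S)=\MS_S$.
We let $\cG(S)$ be the $\infty$-category of complete filtered modules over the Hodge-completed derived de Rham complex of $S/\Q$.
\item[$(p)$] $S$ is of finite type over $W_n(\kappa)$, where $\kappa$ is a perfect field of characteristic $p$, and $\cC(S)=\Mod_{\HZ}(\MS_S)$.
Here $\HZ$ is the pullback of the motivic cohomology spectrum of $\Spec\Z$.
We let $\cG(S)=D(S^\Syn)$ be the $\infty$-category of prismatic $F$-gauges of Drinfeld and Bhatt--Lurie \cite{Dr,Bh}.
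\end{itemize}
In both settings there is a symmetric monoidal realization functor on dualizable objects
\[
	\rho\colon\cC(S)^\dual\to\cG(S)^\dual.
\]
It sends the motive of a smooth projective $S$-scheme to the dual of its relative cohomology.

\begin{theorem}\label{thm1}
Let $S_0\to S$ be a nilpotent thickening in setting $(0)$ or $(p)$.
Then the square of $\infty$-categories
\[
\xymatrix{
	\cC(S)^\dual \ar[r]^\rho \ar[d] & \cG(S)^\dual \ar[d] \\
	\cC(S_0)^\dual \ar[r]^\rho & \cG(S_0)^\dual
}
\]
is cartesian.
\end{theorem}

The statement is integral, and it needs neither divided powers nor a bound on the weights.
It says in particular that every deformation of the realization of a motive is motivic, even if the variety we started from does not deform.
For example, ordinary varieties need not lift modulo $p^2$ \cite{AZ}, but their motives always do.

\begin{theorem}\label{thm2}
Let $\kappa$ be an algebraically closed field of characteristic $p$.
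The motive of an ordinary smooth projective $\kappa$-variety has a canonical lift to $W_n(\kappa)$ for every $n$.
These lifts are compatible with change of $n$, with products, and with all algebraic correspondences between ordinary varieties.
\end{theorem}

\subsection{Descent of motives}

A nilpotent thickening is a degenerate abstract blowup, and Theorem \ref{thm1} is a special case of our main result.

\begin{theorem}\label{thm3}
In setting $(0)$ or $(p)$, let $Y\to S$ be proper and an isomorphism outside a closed subscheme $Z$, and let $D$ be the preimage of $Z$.
Then the square
\[
\xymatrix{
	\cC(S)^\dual \ar[r]^\rho \ar[d] & \cG(S)^\dual \ar[d] \\
	\cC(Y)^\dual\times_{\cC(D)^\dual}\cC(Z)^\dual \ar[r]^\rho & \cG(Y)^\dual\times_{\cG(D)^\dual}\cG(Z)^\dual
}
\]
is cartesian.
Consequently, writing $L_\cdh$ for cdh sheafification on $S$-schemes of finite type, we have
\[
	\cC^\dual \simeq L_\cdh\cC^\dual\times_{L_\cdh\cG^\dual}\cG^\dual.
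\]
\end{theorem}

Thus a motive over a singular scheme is a cdh-local motive together with a descent of its realization.

This has a long history at the level of cohomology groups.
The fiber of the cyclotomic trace is nil-invariant \cite{Go,DGM} and satisfies cdh descent \cite{LT}.
Elmanto--Morrow \cite{EM} and Bouis \cite{Bo} define the motivic cohomology of singular schemes by a fiber product of the above shape.
The deformation of cycle classes is studied from this point of view in \cite{BEK,AMMN}.
Those results concern morphisms between given motives, whereas Theorem \ref{thm3} also constructs objects.
For objects, the closest earlier results we know are the classical theorem and its extension to $1$-motives \cite{BM}.

The proof starts from the evident candidate for a glued motive, which is a fiber product in the large category $\cC(S)$.
The difficulty is to show that this candidate is dualizable, and we do so by proving that gluing commutes with tensor products.
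There are three steps.
We show that excision for all blowups can be tested on the single derived thickening $\Spec(\cO\oplus\cO[1])$.
We prove a rigidity of isogenies for perfect $F$-gauges.
Finally, we generate all $F$-gauges from one supersingular elliptic curve.
The main external inputs are proper base change in $\MS$, due to R.~Zhang \cite{Zh}, and the results of \cite{EM,Bo,Bo2} for split square-zero extensions.

\begin{remark}
In setting $(p)$ we treat $\HZ$-modules and not arbitrary motivic spectra.
We also make no claim about algebraizing a compatible system of deformations over a complete local ring.
\end{remark}

\subsection{Organization of the paper}

Section \ref{Exc} contains the excision criteria.
Section \ref{Glu} constructs realization functors and proves an axiomatic gluing theorem.
Its hypotheses are verified in Section \ref{Zero} for setting $(0)$ and in Section \ref{Gau} for setting $(p)$.
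Section \ref{App} deduces the theorems above.

\section{Excision for motivic spectra}\label{Exc}

We reduce excision for abstract blowups first to invariance under thickenings, and then to invariance under one particular thickening (Proposition \ref{prop:test}).

\subsection{Conventions}

\begin{p}[Schemes]
We fix an affine noetherian scheme $B$ of finite Krull dimension.
Let $\Sch$ be the $\infty$-category of derived $B$-schemes whose classical truncation is of finite type over $B$, with a tacit bound on cardinalities.
Fiber products and zero loci $V(g_1,\dotsc,g_r)$ are derived.
Closed immersions and proper maps are defined on classical truncations.
A \textit{thickening} is a surjective closed immersion.
For $m\ge1$ we put $B_m=\Spec\LSym(\cO_B[m])$.
Thus $B_1=V(0)=\Spec(\cO_B\oplus\cO_B[1])$, and $B_1\to B$ is a thickening.
\end{p}

\begin{p}[Blowup squares]
A \textit{blowup square} $Q$ over $S$ is a commutative square
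\[
\xymatrix@-0.7pc{
	D \ar[r] \ar[d] & Y \ar[d] \\
	Z \ar[r] & S
}
\]
in $\Sch$ in which the horizontal maps are closed immersions, $Y\to S$ is proper, $D$ is set-theoretically the preimage of $Z$, and $(Y\setminus D)_\red\to(S\setminus Z)_\red$ is an isomorphism.
Such squares are stable under base change.
Thickenings are the case $Y=\emptyset$.
We call $Q$ \textit{elementary} if it is the base change of the blowup of $\A^r_B$ at the origin along a map $S\to\A^r_B$.
\end{p}

\begin{p}[Motivic spectra]\label{p:MS}
The $\infty$-category $\MS_S$ is a localization of lax $\PP^1$-spectra, in the sense of \cite{AI}, in Nisnevich sheaves of spectra on $\Sm_S$.
It satisfies Nisnevich descent in $S$.
We write $M(X)=\Sigma^\infty_{\PP^1}X_+$ and $E(q)=\Sigma_{\PP^1}^qE[-2q]$.
For any $X\to S$, we write $E_X$ for the pullback of $E$ and $E(X)$ for its spectrum of global sections.
Motivic spectra satisfy excision for smooth blowups \cite[Proposition 2.2]{AHI}, and $M(X)$ is dualizable if $X$ is smooth and projective \cite[Theorem 1.1]{AHI2}.

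Pullback is levelwise pullback followed by localization.
Pushforward is computed levelwise and preserves colimits.
Along a closed immersion it is conservative, because smooth schemes lift Zariski locally.
The presheaf $E(-)$ sends cofiltered limits with affine transition maps to colimits, because the objects of $\Sm_S$ and the conditions defining $\MS_S$ are finitely presented.
\end{p}

\begin{theorem}[{Zhang \cite[Theorem 1.1]{Zh}}]\label{thm:Zh}
For a proper map $g$ of qcqs derived schemes, the functor $g_*$ on motivic spectra commutes with arbitrary base change and satisfies the projection formula.
\end{theorem}

The same then holds for modules over a motivic $\mathbb{E}_\infty$-ring spectrum pulled back from $B$.

\subsection{From thickenings to blowups}

The use of derived blowups in the next lemma follows Kerz--Strunk--Tamme \cite{KST} and Khan \cite{Kh}.

\begin{lemma}\label{lem:cdh}
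Let $E$ be a Zariski sheaf of spectra on $\Sch_{/S}$.
If $E$ inverts thickenings and sends elementary squares to cartesian squares, then it sends all blowup squares to cartesian squares.
\end{lemma}
\begin{proof}
For a closed subset $Z$ of $X$, the spectrum $E(X,Z)=\fib(E(X)\to E(Z))$ is well-defined.

First let $X=X_1\cup X_2$ be a closed cover.
We may assume that $X$ is affine, with $X_1=V(z_1,\dotsc,z_r)$ and $X_2=V(z_{r+1},\dotsc,z_s)$.
Let $\tilde X\subset\PP^{s-1}_X$ be the elementary blowup along $(z_1,\dotsc,z_s)$.
Let $\tilde X_i$ and $P$ be the preimages of $X_i$ and $X_1\cap X_2$.
The sets $\tilde X_1\setminus P$ and $\tilde X_2\setminus P$ lie in disjoint linear subspaces of $\PP^{s-1}_X$.
Hence, Zariski locally on $\tilde X$, one of the $\tilde X_i$ is $P$ and the other is $\tilde X$.
It follows that $E(\tilde X,P)\simeq E(\tilde X_1,P)\oplus E(\tilde X_2,P)$.
Since $\tilde X_i\to X_i$ is also an elementary blowup, this reads
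\[
	E(X,X_1\cap X_2)\simeq E(X_1,X_1\cap X_2)\oplus E(X_2,X_1\cap X_2),
\]
which is excision for the closed cover.

Next let $Y$ be the classical blowup of an affine scheme $X$ in an ideal $(z_1,\dotsc,z_s)$ with zero set $Z$.
The elementary blowup is the union of $Y$ and $\PP^{s-1}_Z$.
By the first step, $E(X,Z)\simeq E(Y,Z\times_XY)$.
This extends to arbitrary $X$ by Zariski descent.

Finally, let $Y\to X$ be a proper map of reduced schemes which is an isomorphism outside $Z$.
By \cite{RG}, it is dominated by a blowup $X'\to X$ with center supported in $Z$.
After multiplying ideals, we may assume that the support is exactly $Z$.
In the same way, $X'\to Y$ is dominated by a blowup $Y'\to Y$ whose center is supported exactly on the preimage of $Z$.
We conclude by applying the two out of six property to the relative terms along $Y'\to X'\to Y\to X$.
\end{proof}

\subsection{A single test}

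\begin{definition}[Big spectrum]
A \textit{big spectrum} $N$ consists of objects $N_S\in\MS_S$ for $S\in\Sch$, together with coherent maps $g^*N_S\to N_T$ for $g\colon T\to S$ which are equivalences when $g$ is smooth.
It defines Nisnevich sheaves $N(q)$ on $\Sch$.
For a blowup square $Q$ over $S$, let $N_Q\in\MS_S$ be the total fiber of the square formed by $N_S$ and the pushforwards of $N_Y$, $N_Z$, $N_D$.
For a thickening $Z\to S$, we denote it by $N_{Z/S}$.
\end{definition}

\begin{proposition}\label{prop:test}
Let $N$ be a big spectrum such that:
\begin{enumerate}
\item The formation of $N_Q$ commutes with base change in $\Sch$.
\item The functor $Z\mapsto N_{Z/S}$ sends cofiltered limits of thickenings to colimits.
\item $N_{B_1/B}=0$.
\end{enumerate}
Then $N_Q=0$ for every blowup square $Q$.
\end{proposition}
\begin{proof}
The assertion holds for the blowup of $\A^r_B$ at the origin, by smooth blowup excision for $N_B$.
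By (i), it holds for all elementary squares.
By Lemma \ref{lem:cdh}, it remains to treat thickenings, and we may assume that they are affine.

Let $\mathcal{S}$ be the class of thickenings with $N_{Z/S}=0$.
It is stable under base change and cofiltered limits.
It has the two out of three property, since closed pushforward is conservative.
If $B_m\to B$ is in $\mathcal{S}$, then so is its zero section, and hence so is $B_{m+1}=B\times_{B_m}B\to B$.
Thus all these maps are in $\mathcal{S}$ by (iii).
A map of animated rings which is bijective on $\pi_0$ is a transfinite composite of cobase changes of them.
Therefore $N(q)(X)$ depends only on the classical truncation of $X$.

Next let $Q$ be the square of the closed cover $V(xy)=V(x)\cup V(y)$ in $\A^2_B$.
We claim that $N_Q=0$.
Its pushforward $N'$ to $\A^2_B$ vanishes away from the origin.
Let $X$ be \'etale over an affine space over $\A^2_B$, with fiber $T$ over the origin.
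Then $T$ has a common \'etale neighborhood in $X$ and in $T\times\A^2$, compatibly with the maps to $\A^2_B$.
By Nisnevich excision, it suffices to show that $N'(q)(T\times\A^2)=0$.

Put $\ell=T\times\A^1$.
The elementary blowup of $\ell$ along $(x,0)$ is $\ell\cup\PP^1_T$, where the two components are glued transversally along $T$.
Its center and exceptional divisor have classical truncations $T$ and $\PP^1_T$.
Hence pullback gives an equivalence
\[
	N(q)(\ell,T)\xrightarrow{\sim}N(q)(\ell\cup\PP^1_T,\PP^1_T).
\]
Restriction to $\ell$ is a retraction of this map, so it is also an equivalence.
Removing $\infty\in\PP^1$ by Zariski excision proves the claim.

Now let $g$ be a function on an affine $S$.
The base change of $Q$ along $(g,g)\colon V(g^2)\to V(xy)$ has $Y=Z=V(g)$ and $D=V(g,g)$.
The map $D\to Y$ is an isomorphism on classical truncations, so $V(g)\to V(g^2)$ is in $\mathcal{S}$.
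If $g$ is nilpotent, then $V(g^{2^r})\to S$ is an isomorphism on classical truncations for large $r$.
So $V(g)\to S$ is in $\mathcal{S}$.
By induction, so is $V(g_1,\dotsc,g_r)\to S$ for nilpotent $g_i$.
Every thickening of $S$ maps to one of these by an isomorphism on classical truncations.
\end{proof}

The test object can be computed before localization.
Let $k_0$ be $\Z$ or $\Q$, and suppose that $B$ is a $k_0$-scheme.
For a sheaf $F$ on $\Sm_{k_0}$, let $F^\flat$ be its left Kan extension from smooth to animated $k_0$-algebras.

\begin{lemma}\label{lem:lke}
Let $E\in\MS_{k_0}$ have levels $E_q$.
Then the pushforward of $E_{B_1}$ to $B$ is the localization of the lax spectrum whose $q$-th level is the sheafification of $R\mapsto E_q^\flat(R\oplus R[1])$.
\end{lemma}
\begin{proof}
Let $s\colon\Spec k_0\to\A^1_{k_0}$ and $z\colon B\to\A^1_{k_0}$ be the zero maps.
Their fiber product is $B_1$.
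By Theorem \ref{thm:Zh}, the object in question is $z^*s_*E$.
So it suffices to show, for every Nisnevich sheaf of spectra $F$, that the sheaf pullback of $s_*F$ along $z$ maps isomorphically to the sheafification of $R\mapsto F^\flat(R\oplus R[1])$.
Both sides preserve colimits, so we may take $F=\Sigma^\infty_+X$ with $X$ smooth affine.

For an animated $k_0[x]$-algebra $R$, put $X'(R)=X(R\otimes_{k_0[x]}k_0)$.
Comparing stalks shows that $s_*F$ is the sheafification of $\Sigma^\infty(X'/\GG_m)$.
The functor $X'$ preserves filtered colimits and pullbacks along surjections, and it sends henselian surjections to surjections.
By Mathew's criterion \cite[Proposition A.0.1]{EHKSY}, it is left Kan extended from smooth $k_0[x]$-algebras.
Its pullback along $z$ is therefore $R\mapsto X(R\oplus R[1])$, while the pullback of $\GG_m$ is empty.
\end{proof}

\section{Realization and gluing}\label{Glu}

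We attach a realization functor to any reasonable system of coefficients, and give three conditions under which motives can be glued along it (Theorem \ref{thm:glue}).

\subsection{Coefficient systems}

\begin{definition}[Coefficient system]\label{def:coef}
Let $\cG$ be a Nisnevich sheaf on $\Sch$ of presentably symmetric monoidal stable $\infty$-categories.
Let $\varpi\colon\one\to L$ be a map to an invertible object of $\cG(B)$.
Write $\Gamma(S,-)$ for the spectrum of maps from the unit, and $\cH(X/S)=g_*\one$ for $g\colon X\to S$.
We call $(\cG,\varpi)$ a \textit{coefficient system} if:
\begin{enumerate}
\item Every $g_*$ preserves colimits and satisfies base change and the projection formula. It is conservative if $g$ is affine.
\item $\cH(-/B)$ sends the blowup square of $\A^r_B$ at the origin to a cartesian square, and the reduced part of $\cH(\PP^1_B/B)$ is invertible. We denote this part by $\one\{-1\}[-2]$.
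\item For affine $S$, the restriction of $\cH(-/S)$ to affine $S$-schemes is left Kan extended from affine spaces.
\item The functor $G\mapsto\Gamma(S,G\otimes\fib(\varpi))$ preserves colimits.
\end{enumerate}
We put $\Gamma(S,G)[1/\varpi]=\colim_m\Gamma(S,G\otimes L^m)$.
\end{definition}

\begin{construction}[Realization]\label{cons:real}
Fix an uncountable regular cardinal $\lambda$ such that the subcategories $\cG(S)^\lambda$ of $\lambda$-compact objects contain all $\cH(X/S)$ and are stable under tensor products and pullbacks.
Put
\[
	\cG^\natural(S)=\mathrm{Ind}(\cG(S)^{\lambda,\mathrm{op}})=\mathrm{Fun}^{\mathrm{ex}}(\cG(S)^\lambda,\mathrm{Sp}).
\]
By (i), the functor $\Sm_S\to\cG^\natural(S)$ given by $X\mapsto\cH(X/S)$ is symmetric monoidal.
By (ii) and the universal property of $\MS_S$, it extends to a symmetric monoidal left adjoint $\MS_S\to\cG^\natural(S)$, natural in $S$.
Let $U$ be its right adjoint.

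Suppose that we are given an $\mathbb{E}_\infty$-ring $A$ in $\MS_B$ and an $\mathbb{E}_\infty$-map $A\to U(\one)$.
Put $\cC(S)=\Mod_A(\MS_S)$.
The left adjoint then factors through a symmetric monoidal functor $\cC(S)\to\cG^\natural(S)$, whose right adjoint we still call $U$.
This functor preserves compact objects, so it sends $\cC(S)^\dual$ into $\cG(S)^{\dual,\mathrm{op}}$.
Composing with duality gives the \textit{realization}
\[
	\rho\colon\cC(S)^\dual\to\cG(S)^\dual.
\]

For $G\in\cG(S)$, let $\hat G=\Gamma(S,-\otimes G)\in\cG^\natural(S)$.
This is lax symmetric monoidal in $G$, and it is corepresented by $G^\vee$ if $G$ is dualizable.
Hence $\Phi(G)=U(\hat G)$ defines an exact lax symmetric monoidal functor $\Phi\colon\cG(S)\to\cC(S)$.
It commutes with pushforwards, by the projection formula in $\cG$, and for smooth $X$ we have
\[
	\Phi(G)(q)(X)=\Gamma(X,G\{q\}).
\]
For dualizable $M$, the unit $M\to\Phi\rho(M)$ induces an equivalence $\Phi(G)\otimes M\simeq\Phi(G\otimes\rho M)$.
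\end{construction}

The functor $\Phi$ need not preserve colimits or commute with pullback.
We therefore use its torsion part
\[
	\Psi(G)=\colim_m\Phi(G\otimes\fib(\varpi^m)).
\]
There are natural pairings $\Psi(G)\otimes\Phi(G')\to\Psi(G\otimes G')$.
There is also a natural map $\Psi(G)\to\Phi(G)$, whose cofiber has sections $\Gamma(X,G\{q\})[1/\varpi]$.

\begin{lemma}\label{lem:Psi}
The functor $\Psi$ preserves colimits and commutes with pushforwards and pullbacks.
If $g\colon T\to S$ is proper, $M\in\cC(T)^\dual$, and $G\in\cG(S)$, then the map
\[
	\Psi(G)\otimes g_*M\to\Psi(G)\otimes\Phi(g_*\rho M)\to\Psi(G\otimes g_*\rho M)
\]
is an equivalence.
\end{lemma}
\begin{proof}
Colimits are preserved by (iv), and the compatibility with pushforwards is inherited from $\Phi$.
For pullback along $g\colon T\to S$, we may assume that $S$ and $T$ are affine.
The presheaf $X\mapsto\Psi(G_X)(q)(X)$ on affine $S$-schemes is obtained by applying a colimit-preserving functor to $\cH(X/S)$.
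By (iii), it is left Kan extended from affine spaces, hence from smooth affine $S$-schemes.
So the levelwise pullback of $\Psi(G)$ is $\Psi(g^*G)$, which is already local.

By Theorem \ref{thm:Zh}, the last map of the statement is identified with the composite of equivalences
\[
	\Psi(G)\otimes g_*M\simeq g_*(\Psi(g^*G)\otimes M)\simeq g_*\Psi(g^*G\otimes\rho M)\simeq\Psi(G\otimes g_*\rho M).\qedhere
\]
\end{proof}

\subsection{The gluing theorem}

\begin{p}
For a blowup square $Q$ over $S$, put $\cC(Q)=\cC(Y)\times_{\cC(D)}\cC(Z)$.
Let $f^*\colon\cC(S)\to\cC(Q)$ be the pullback.
Its right adjoint $f_*$ is the fiber product of the three pushforwards, so it satisfies base change and the projection formula.
We use the same notation for $\cG$.
Let $I_Q\in\cC(S)$ and $\cI_Q\in\cG(S)$ be the fibers of $\one\to f_*\one$.
There is a natural map $I_Q\to\Phi(\cI_Q)$.
\end{p}

\begin{theorem}\label{thm:glue}
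In the situation of Construction \ref{cons:real}, assume the following.
\begin{itemize}[leftmargin=2.4em]
\item[\upshape(R)] For every $F\in\cG(S)^\dual$, the presheaf $\Gamma(-,F)[1/\varpi]$ on $\Sch_{/S}$ inverts thickenings.
\item[\upshape(T)] The map $I_{B_1/B}\to\Phi(\cI_{B_1/B})$ is an equivalence.
\item[\upshape(G)] For affine $S$, the objects $g_*\rho M$, with $g\colon T\to S$ proper and $M\in\cC(T)^\dual$, generate $\cG(S)$ under colimits.
\end{itemize}
Then, for every blowup square $Q$ over $S$, the functor
\[
	\Theta\colon\cC(S)^\dual\to\cC(Q)^\dual\times_{\cG(Q)^\dual}\cG(S)^\dual
\]
is an equivalence.
\end{theorem}
\begin{proof}
\textit{Step 1: relative terms are torsion.}
By (i) and (ii) of Definition \ref{def:coef}, we have $\cI_Q=0$ for elementary $Q$.
So (R) allows us to apply Lemma \ref{lem:cdh} to $\Gamma(-,F\{q\})[1/\varpi]$.
For all $Q$ and all dualizable $F$, this gives
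\begin{equation}\label{eq:tors}
	\Psi(\cI_Q\otimes F)\xrightarrow{\sim}\Phi(\cI_Q\otimes F).
\end{equation}

\textit{Step 2: the unit.}
Consider the big spectrum $N=\fib(\one\to\Phi(\one))$.
By \eqref{eq:tors}, we have $N_Q\simeq\fib(I_Q\to\Psi(\cI_Q))$.
This commutes with base change by Theorem \ref{thm:Zh} and Lemma \ref{lem:Psi}.
It sends cofiltered limits of thickenings to colimits by \ref{p:MS} and Definition \ref{def:coef}(iii).
By (T) and Proposition \ref{prop:test}, $N_Q=0$ for all $Q$.
In other words,
\begin{equation}\label{eq:unit}
	I_Q\xrightarrow{\sim}\Phi(\cI_Q).
\end{equation}

\textit{Step 3: the candidate.}
Let $P=(M,F)$ be an object of the target of $\Theta$, with its equivalence $\rho M\simeq f^*F$.
Put
\[
	V(P)=f_*M\times_{\Phi(f_*f^*F)}\Phi(F)\in\cC(S).
\]
This is the restriction of the right adjoint of $\cC(S)\to\cC(Q)\times_{\cG^\natural(Q)}\cG^\natural(S)$, so it is lax symmetric monoidal.
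By \eqref{eq:tors}, there is a fiber sequence
\begin{equation}\label{eq:V}
	\Psi(\cI_Q\otimes F)\to V(P)\to f_*M.
\end{equation}
It shows that $V$ commutes with base change.
Moreover $V(\one)\simeq\one$ by \eqref{eq:unit}.

\textit{Step 4: the map $f^*V(P)\to M$ is an equivalence.}
It suffices to check this on $Z$ and on $Y$.
After base change to either of them, the corresponding corner acquires a section.
So we must show that $V(P)\to\sigma^*M$ is an equivalence whenever $\sigma$ is a section of $Z\to S$ or of $Y\to S$.

For a scheme $T$ over one of the three corners, let $n(T)$ be the pushforward to $S$ of
\[
	M_T\otimes N_T=\fib(M_T\to\Phi\rho M_T).
\]
By Step 2, $n$ sends blowup squares to cartesian squares.
Taking fibers over $\Phi(F)$, we must show that
\[
	n(Y)\times_{n(D)}n(Z)\to n(S)
\]
is an equivalence, where $S$ is placed over a corner by $\sigma$.
If $\sigma$ is a section of $Z$, then $\sigma$ and $D\to Y$ are thickenings, and we are done.
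If $\sigma$ is a section of $Y$, then $Y$ is the union of the closed subschemes $\sigma(S)$ and $D$.
With $Z'=S\times_YD$, we get $n(Y)\simeq n(S)\times_{n(Z')}n(D)$.
The source of our map is then $n(S)\times_{n(Z')}n(Z)$.
This is $n(S)$, because $Z'\to Z$ is a thickening.

\textit{Step 5: linearity.}
The theorem is Zariski local on $S$, so from now on $S$ is affine.
We claim that, for every $G\in\cG(S)$, the map
\begin{equation}\label{eq:lin}
	\Psi(G)\otimes V(P)\to\Psi(G)\otimes\Phi(F)\to\Psi(G\otimes F)
\end{equation}
is an equivalence.
By \eqref{eq:V} and Lemma \ref{lem:Psi}, it suffices to prove that
\[
	\mu_{G'}\colon\Psi(G)\otimes\Psi(\cI_Q\otimes G')\to\Psi(G\otimes\cI_Q\otimes G')
\]
is an equivalence for every $G'\in\cG(S)$.
For $G'=\one$, the equivalences \eqref{eq:tors} and \eqref{eq:unit} identify it with $\Psi(G)\otimes I_Q\to\Psi(G\otimes\cI_Q)$.
This is an equivalence by Lemma \ref{lem:Psi}.
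For $G'=g_*\rho M'$ as in (G), the same lemma and the associativity of the pairings identify $\mu_{G'}$ with $\mu_\one\otimes g_*M'$.
Both sides preserve colimits in $G'$, so the claim follows from (G).

\textit{Step 6: conclusion.}
Let $P'=(M',F')$ be a second object.
By \eqref{eq:V}, the map $V(P)\otimes V(P')\to V(P\otimes P')$ is the middle term of a map of fiber sequences whose outer terms are
\[
	\Psi(\cI_Q\otimes F)\otimes V(P')\to\Psi(\cI_Q\otimes F\otimes F'),\qquad
	f_*M\otimes V(P')\to f_*(M\otimes M').
\]
The first is an equivalence by \eqref{eq:lin}.
The second is an equivalence by Step 4 and the projection formula.
Thus $V$ is symmetric monoidal.
In particular, it takes values in $\cC(S)^\dual$ and is right adjoint to $\Theta$.
The unit and counit are monoidal transformations between symmetric monoidal functors on $\infty$-categories in which every object is dualizable.
Such transformations are invertible.
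\end{proof}

\subsection{The test for motivic cohomology}

\begin{p}[Motivic cohomology]\label{p:EM}
Suppose either that $k_0=\Q$, or that $k_0=\Z$ and $p$ is nilpotent on $B$.
In the first case, let $\Z(q)^\TC$ be the $q$-th step of the Hodge filtration on Hodge-completed derived de Rham cohomology over $\Q$.
In the second case, let it be syntomic cohomology $\Z_p(q)$.
Let $\HZ\in\MS_{k_0}$ represent the classical motivic complexes $\Z(q)$.
The filtered trace map gives an $\mathbb{E}_\infty$-map from $\HZ$ to the spectrum representing $\Z(*)^\TC$; see \cite{EM} and \cite[\S6]{AHI2}.

By \cite{EM,Bo}, on classical $B$-algebras the induced map $\Z(q)^\flat\to\Z(q)^\TC$ factors through a Nisnevich sheaf $\Z(q)^\mot$ which preserves filtered colimits.
We use the following properties.
\begin{enumerate}[label=(\alph*)]
\item The fiber of $\Z(q)^\mot\to\Z(q)^\TC$ is a cdh sheaf, and in particular is nil-invariant.
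\item For a local ring $R$, we have $\Z(q)^\flat(R)\simeq\tau^{\le q}\Z(q)^\mot(R)$; see \cite[Theorem 7.7]{EM} and \cite[Theorem D]{Bo2}.
\item For a nilpotent ideal $J\subset R$, the fiber of $\Z(q)^\TC(R)\to\Z(q)^\TC(R/J)$ lies in cohomological degrees $\le q$.
In the $p$-adic case this is \cite[Theorem 5.2]{AMMN}.
Over $\Q$, the fiber is the relative term of $L\Omega^{<q}[-1]$, by Lemma \ref{lem:R0} below.
\end{enumerate}
\end{p}

\begin{lemma}\label{lem:T}
Let $\cG$ be a coefficient system which satisfies \textup{(R)} and for which $\Phi(\one)$ represents $\Z(*)^\TC$.
Then \textup{(T)} holds for $A=\HZ$ and the trace map.
\end{lemma}
\begin{proof}
For a connective perfect $\cO_B$-module $K$, let $J_K$ be the lax spectrum whose $q$-th level is the sheafification of
\[
	R\mapsto\fib\bigl(\Z(q)^\flat(R)\to\Z(q)^\flat(R\oplus R\otimes K)\bigr)[2q].
\]
Let $\cI_K$ be the fiber of $\one\to\cH(\Spec(\cO_B\oplus K)/B)$.
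We have natural maps $J_K\to\Phi(\cI_K)\leftarrow\Psi(\cI_K)$.
The second is an equivalence by (R), applied to the zero section.
If $K$ is finite free, the first is an equivalence by (a), (b) and (c).

Write $\cO_B[1]$ as the realization of a simplicial finite free module.
The functor $K\mapsto\Psi(\cI_K)$ preserves this colimit by Definition \ref{def:coef}(iii).
So does $K\mapsto J_K$, because for smooth affine $X$ and discrete $R$ we have
\begin{equation}\label{eq:tan}
	X(R\oplus R\otimes K)=\coprod_{x\in X(R)}\Omega^\infty(x^*T_X\otimes K).
\end{equation}
Hence $J_{\cO_B[1]}\simeq\Phi(\cI_{B_1/B})$.
By Lemma \ref{lem:lke}, the localization of the left hand side is $I_{B_1/B}$.
\end{proof}

\section{Hodge-filtered de Rham realization}\label{Zero}

In this section $B$ is a $\Q$-scheme.
We verify the hypotheses of Theorem \ref{thm:glue} for filtered de Rham coefficients, with $A$ the sphere spectrum.

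\subsection{Filtered crystals}

\begin{p}
For an animated $\Q$-algebra $R$, let $\dR_R$ be its Hodge-completed derived de Rham complex over $\Q$.
It is a commutative algebra in complete decreasingly filtered complexes, with $\gr^q\dR_R=\wedge^qL_R[-q]$.
Let $\cG(\Spec R)$ be its $\infty$-category of modules, and extend $\cG$ to $\Sch$ by descent.
We call the dualizable objects \textit{filtered crystals}.
For example, if $S$ is smooth over $\overline\Q$, a flat bundle with a finite Griffiths transverse filtration by subbundles gives a filtered crystal through its de Rham complex.

The twist is given by $\Fil^a(G\{q\})=\Fil^{a+q}G$.
We take for $\varpi$ the transition map $t\colon\one\to\one\{-1\}$.
The functor $R\mapsto\dR_R$ preserves colimits, which gives (i) and (iii) of Definition \ref{def:coef}.
Condition (ii) is checked on graded pieces, where it is the usual computation of Hodge cohomology.
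Condition (iv) says that $\gr$ preserves colimits.
Hypothesis (G) holds because the objects $\one\{q\}=\rho(\one(q))$ and their shifts generate $\cG(\Spec R)$.
\end{p}

\begin{lemma}\label{lem:R0}
This coefficient system satisfies \textup{(R)}.
\end{lemma}
\begin{proof}
Let $R\to R_0$ define a thickening, let $\cI=\fib(\dR_R\to\dR_{R_0})$, and let $F$ be a filtered crystal on $R$.
Write $|G|=\colim_q\Fil^{-q}G$.
We must show that $|\cI\otimes F|=0$.
On objects with $\gr^q=0$ for $q<-w$, the functor $|{-}|$ equals $\Fil^{-w}$, so it preserves limits.
Such a $w$ exists for $F$, since $\gr F$ is a perfect module over a non-negatively graded ring.

Filter $\dR_R$ by the ideals $\dR_R^{\ge a}$ with $\Fil^q\dR_R^{\ge a}=\Fil^{\max(q,a)}\dR_R$.
The induced filtration on $\cI\otimes F$ is finite on each $\gr^q$, so it is complete.
The successive quotients of $\dR_R$ are twists of trivially filtered, bounded below $R$-modules.
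Moreover $F\otimes_{\dR_R}R$ is a dualizable complete filtered $R$-module, hence a finite extension of twists of perfect $R$-modules.
Since $\dR_{R_0}\otimes_{\dR_R}R=\dR_{R_0/R}$, we are reduced to showing that
\[
	K\to|K\otimes_R\dR_{R_0/R}|
\]
is an equivalence for every bounded below $R$-module $K$, where the tensor product is completed.
Using the Postnikov tower and the powers of the nilpotent ideal, we may assume that $K$ is a discrete module over $R'=\pi_0R_0$.

The target is then $|K\otimes_{R'}\dR_{C/R'}|$, where $C=R'\otimes_RR_0$ has $\pi_0C=R'$.
Represent $C$ by a semifree dg algebra $\Sym_{R'}(W)$ with $W$ in homological degrees $\ge1$.
Our complex is the Hodge completion of $K\otimes\Sym(W\oplus dW)$, and the differential does not decrease word length.
A word of total degree $m$ has at most $m$ letters from $W$.
So the Hodge completion is also the completion for word length.
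The associated graded pieces for word length are $K\otimes\Sym^j$ of the cone of an identity map.
They are acyclic for $j>0$, since we are in characteristic zero.
\end{proof}

\subsection{The sphere spectrum}

We use Hoyois's theorem \cite{Ho} that the rational sphere splits as $\mathrm{H}\Q\times\one_\Q^-$ in $\MS$, and that $\one_\Q^-$ vanishes over $\Q(i)$.
Over $\Q$, the spectrum $\mathrm{H}\Q$ is $\A^1$-invariant and agrees with $\HZ\otimes\Q$ \cite{AHI2,CD}.

\begin{proposition}\label{prop:sphere}
Hypothesis \textup{(T)} holds for $A=\one$.
\end{proposition}
\begin{proof}
Let $k\colon B_1\to B$ be the projection and let $I=\fib(\one\to k_*\one)\in\MS_B$.
By Lemma \ref{lem:T}, it suffices to show that $I\simeq I\otimes\HZ$.
This will follow if $I$ is rational and $I\otimes\one_\Q^-=0$.

By \eqref{eq:tan}, the cofiber of $\Sigma^\infty_+X(R)\to\Sigma^\infty_+X(R\oplus R[1])$ is a sum of reduced suspension spectra of classifying spaces of $\Q$-vector spaces.
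It is therefore rational.
Passing to colimits, the fiber of $F^\flat(R)\to F^\flat(R\oplus R[1])$ is rational for every sheaf of spectra $F$.
Hence $I$ is rational by Lemma \ref{lem:lke}.

Let $O\subset\PP^1_\Q$ be the complement of $V(1+x^2)$.
By Nisnevich excision, $M(\PP^1)/M(O)$ is a quotient of motives of smooth $\Q(i)$-schemes, so it is killed by $\one_\Q^-$.
The points $0$ and $\infty$ define homotopic maps $\one\to M(\PP^1)$ by \cite[Theorem 4.1]{AHI}.
After tensoring with $\one_\Q^-$, they thus define homotopic maps to $M(O)$.
Composing with $1/(1+x^2)\colon O\to\A^1$, we see that the points $1$ and $0$ of $\A^1$ become homotopic.

The scaling action of the monoid $\A^1$ on $B_1$ gives a map $M(\A^1)\otimes k_*\one\to k_*\one$.
At $1$ it is the identity.
At $0$ it is the composite $k_*\one\to\one\to k_*\one$ defined by the zero section.
Therefore $\one\to k_*\one$ becomes an equivalence after tensoring with $\one_\Q^-$.
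\end{proof}

The same computation gives a criterion for arbitrary motivic spectra.
Let $H=\Phi(\one/t)\in\MS_B$ represent Hodge cohomology, where $\one/t$ is the cofiber of $\one\{1\}\to\one$.

\begin{corollary}
For $E\in\MS_B$, the following are equivalent:
\begin{enumerate}
\item $E\otimes H=0$.
\item Every $E(q)$ inverts thickenings in $\Sch$.
\item Every $E(q)$ sends blowup squares in $\Sch$ to cartesian squares.
\end{enumerate}
\end{corollary}
\begin{proof}
By Theorem \ref{thm:Zh} and Proposition \ref{prop:test}, both (ii) and (iii) are equivalent to $E\otimes I=0$, with $I$ as above.
The de Rham complex of $\Q\oplus\Q[1]$ is the completion of $\Lambda(e)\otimes\Q[de]$.
For $w\ge1$, its summand spanned by $e(de)^{w-1}$ and $(de)^w$ is $(\one/t)\{-w\}$.
Since $\Psi$ preserves colimits, Proposition \ref{prop:sphere} gives $I\simeq\bigoplus_{w\ge1}H(-w)[-1]$.
\end{proof}

\section{Prismatic $F$-gauges}\label{Gau}

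In this section $B=\Spec W_n(\kappa)$, with $\kappa$ perfect of characteristic $p$.
We verify the hypotheses of Theorem \ref{thm:glue} for $\cG(S)=D(S^\Syn)$, $\varpi=p$, and $A=\HZ$.

\subsection{Recollections}

We refer to \cite{Dr,BL2,Bh} for the following facts, and to \cite[\S6]{GM} for their extension to animated rings.

\begin{p}[Syntomification]\label{p:syn}
A derived $p$-adic formal scheme $X$ has a prismatization $X^\Delta$ with a Frobenius $\varphi$, and a filtered prismatization $X^\Nyg$.
The stack $X^\Syn$ is obtained by identifying two disjoint open immersions $j_\dR,j_\HT\colon X^\Delta\to X^\Nyg$.
There is a map $\pi\colon X^\Nyg\to X^\Delta$ with $\pi j_\dR=\mathrm{id}$ and $\pi j_\HT=\varphi$.
The image of $j_\dR$ is the non-vanishing locus of a section $t$ of a line bundle $\cL$.

Put $\cX=\Z_p^\Syn$.
There is a ring stack $\GG$ over $\cX$ such that $X^\Syn(T)=X(\GG(T))$ for affine $T\to\cX$.
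Locally, $\GG$ is the quotient of the Witt scheme by a flat affine group scheme.
In particular, all three constructions preserve limits.
We have $\Gamma(X^\Syn,\cO\{q\})=\Z_p(q)(X)$, compatibly with products and first Chern classes.

For affine $\Spec R\in\Sch$, the stack $R^\Nyg$ has a flat cover whose \v Cech nerve consists of the stacks $R'^{\Nyg}$ for semiperfectoid $R$-algebras $R'$.
Each of these is the formal Rees stack of the Nygaard filtration \cite[Theorem 6.11.7]{GM}.
That filtration has $\gr^0=R'$ and $\gr^i=0$ for $i<0$.
\end{p}

\begin{p}[The reduced locus]\label{p:red}
There is a section $v_1$ of $\cO\{p-1\}/p$ such that $\cX$ is $(p,v_1)$-adically complete.
The locus $\cX_\red=V(p,v_1)$ has two strata \cite[\S\S6.2, 6.5]{Bh}.
The closed stratum is $B(F_*\GG_a^\sharp\rtimes\GG_m)$ over $\F_p$, and it is locally cut out in $\cX$ by a regular sequence.
The open stratum is $B\GG_m^\sharp=B(\GG_a^\sharp\times\mu_p)$ over $\F_p$.
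Their base points are the \textit{Hodge point} and the \textit{de Rham point}.
Both factor through $\F_p^\Syn$.

Over either point, $\GG$ is a quotient of $\A^1$ by $\GG_a^\sharp$, and the cohomology of a smooth scheme specializes to its Hodge or de Rham cohomology modulo $p$.
Representations of $\GG_a^\sharp$ are modules with a locally nilpotent endomorphism.
So their derived invariants form a conservative functor of cohomological dimension one.
Finally, $v_1$ is nilpotent on $(\Z/p^n)^\Syn$ modulo $p$ \cite[\S5]{AKN}.
\end{p}

\begin{lemma}\label{lem:coef}
The pair $(D((-)^\Syn),p)$ is a coefficient system.
For affine $S$, the pushforward along $S^\Syn\to\cX$ is conservative, and $\Gamma(S,-)/p$ has finite cohomological dimension.
\end{lemma}
\begin{proof}
Call a map of stacks \textit{good} if, after any base change, its pushforward is conservative, has finite cohomological dimension, preserves colimits, and satisfies base change and the projection formula.
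Affine maps are good, and good maps compose.

The map $\GG\to\cX$ is good.
Indeed, it has affine diagonal and locally has a flat affine cover.
The bound on cohomological dimension holds over both strata of \ref{p:red}.
It extends over $\cX_\red$ by the local cohomology triangle, and then over its nilpotent thickenings.
This bound implies the last three properties.
Conservativity can then be checked on the strata.

A closed immersion of affine schemes is a sifted limit of zero loci, which are base changes of the zero sections of affine spaces.
So it induces an affine map on syntomifications.
The map $W(\kappa)^\Syn\to\cX$ is affine too, since $W(\kappa)^\Nyg=\Z_p^\Nyg\otimes W(\kappa)$.
Thus $S^\Syn\to\cX$ is good for affine $S\in\Sch$, and so is the map induced by any morphism between such $S$.
By Zariski descent, this proves (i) of Definition \ref{def:coef}.

Since $v_1$ is nilpotent, $\Gamma(S,G)/p$ is naturally a retract of a finite extension of the complexes $\Gamma(S,G\{q\}/(p,v_1))$.
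These are computed on $\cX_\red$, which has finite cohomological dimension by \ref{p:red}.
This proves (iv) and the last assertion.

For (iii), write a given algebra as a quotient of a finitely generated polynomial algebra $P$.
It is a sifted colimit of $P$-algebras $P/(g_1,\dotsc,g_r)$, and $\cH$ preserves this colimit by affineness over $P^\Syn$.
Each $P/(g_1,\dotsc,g_r)$ is the realization of a bar construction of polynomial algebras, which $\cH$ preserves by (i).
The left Kan extension from polynomial algebras preserves the same colimits, so it agrees with $\cH$.

Condition (ii) concerns schemes defined over $\Z$, so it may be checked on $\cX$, and then at its two points.
There it is the blowup formula and the projective line formula for Hodge and de Rham cohomology.
\end{proof}

\subsection{Generation by an elliptic curve}

Over finite fields, the generation of $F$-gauges by smooth projective varieties is discussed in \cite{CF}, and we understand that it has been proved by Bachmann.
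We give a direct argument for the form we need.

\begin{proposition}\label{prop:G}
Hypothesis \textup{(G)} holds.
\end{proposition}
\begin{proof}
Recall that $\F_p^\Nyg=\Spf(\Z_p[u,t]/(ut-p))/\GG_m$.
Modulo $p$ it has two branches, $u=0$ and $t=0$.
Gluing them along their open points gives a stack $P\simeq\PP^1/\GG_m$ and an affine map $\nu\colon P\to\F_p^\Syn$.
Let $\cO(a,b)$ be the line bundle on $P$ generated in degree $a$ on the first branch and in degree $b$ on the second.
These line bundles generate $D(P)$, and $\nu^*\cO\{-1\}=\cO(1,1)$.

Choose an elliptic curve $C/\F_p$ whose Frobenius endomorphism $\phi$ satisfies $\phi^2=-p$.
Its first crystalline cohomology is free of rank one over the discrete valuation ring $\Z_p[\phi]$.
So it has a basis $e_0$, $e_1=\phi e_0$.
The corresponding summand of $\cH(C/\F_p)$ is $\mathcal{E}[-1]$, where the gauge $\mathcal{E}$ is given by the filtration $\{x:\phi x\in p^iH^1\}$ \cite[\S3.5]{Bh}.
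Thus $\mathcal{E}$ is free on $e_0$ and $e_1$, placed in degrees $0$ and $1$.
Its gluing isomorphism is the divided Frobenius, $e_0\mapsto e_1$, $e_1\mapsto-e_0$.
The endomorphism $\phi$ of $\mathcal{E}$ is $e_0\mapsto te_1$, $e_1\mapsto-ue_0$.
Therefore
\[
	\nu^*\mathcal{E}=\cO(0,1)\oplus\cO(1,0),\qquad
	\mathcal{E}/\phi=\F_p[t]e_0\oplus\F_p[u]e_1=\nu_*\cO(0,1).
\]
By the projection formula, every $\nu_*\cO(a,b)$ is a summand of some $(\mathcal{E}/\phi)\otimes\mathcal{E}^{\otimes m}\{q\}$.
Hence the localizing subcategory generated by the objects $\cH(C^m/\F_p)\{q\}$ contains the image of $\nu_*$.

Let $\mathcal{T}\subset D(\cX)$ be the localizing subcategory generated by the pushforwards of these objects.
The Hodge and de Rham points factor through $P$.
So $\mathcal{T}$ contains the pushforward of the regular representation from each stratum $BK$ of \ref{p:red}.
Each group $K$ is the semidirect product of $\GG_a^\sharp$ with a diagonalizable group.
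Its trivial representation is therefore the fiber of the derivative $\cO(\GG_a^\sharp)\to\cO(\GG_a^\sharp)\otimes\chi$, for a character $\chi$.
Both terms are summands of $\cO(K)$.
Tensoring this fiber sequence with an arbitrary object shows that $\cO(K)$ generates $D(BK)$.
Thus $\mathcal{T}$ contains everything pushed forward from either stratum.
By the local cohomology triangle, it contains everything pushed forward from $\cX_\red$.
By completeness, $\mathcal{T}=D(\cX)$.

For affine $S$, pullbacks from $\cX$ generate $D(S^\Syn)$ by Lemma \ref{lem:coef}.
Let $g\colon T=S\otimes_\Z\F_p\to S$ be the derived reduction modulo $p$.
By base change, the generators of $\mathcal{T}$ pull back to $g_*\cH(C^m_T/T)\{q\}=g_*\rho(M(C^m_T)^\vee(q))$.
\end{proof}

\subsection{Rigidity of isogenies}

Hypothesis (R) plays the role of Drinfeld's rigidity lemma in the proof of the Serre--Tate theorem \cite{Ka}.
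We deduce it from the contracting property of Frobenius, as in Dwork's trick.

\begin{lemma}\label{lem:frob}
Let $R\to R_0$ be a map of truncated animated $\Z/p^n$-algebras which is surjective on $\pi_0$ with nilpotent kernel.
Then, for some $r$, the endomorphism $\varphi^r$ of the arrow $R_0^\Delta\to R^\Delta$ factors through an invertible arrow.
\end{lemma}
\begin{proof}
Call a ring map a \textit{$\varphi$-equivalence} if it induces an isomorphism of the pro-stacks
\[
	\cdots\xrightarrow{\varphi}(-)^\Delta\xrightarrow{\varphi}(-)^\Delta.
\]
This is equivalent to the existence of a factorization as in the statement.
These maps are stable under cobase change and have the two out of three property.

For $\F_p$-algebras, $\varphi$ is induced by the Frobenius of the ring.
So nilpotent surjections of discrete $\F_p$-algebras are $\varphi$-equivalences.
So is $R\to R'=\tau_{\le m-1}R$, for an $m$-truncated $\F_p$-algebra $R$ with $m\ge1$.
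Indeed, the obstruction to a diagonal filler $R'\to R$ in the Frobenius square lies in
\[
	\mathrm{Ext}^1(L_{R'/R},\varphi_*\pi_mR[m])=\mathrm{Hom}(\pi_mR,\varphi_*\pi_mR).
\]
It is the action of Frobenius on $\pi_mR$, which is zero \cite[\S11]{BS}.
This proves the lemma for $\F_p$-algebras.

Next consider $\Z/p^n\to\F_p$.
By quasisyntomic descent \cite{BL2}, $(\Z/p^n)^\Delta$ is the colimit of $\Spf A^\bullet$ for a cosimplicial bounded prism $(A^\bullet,I)$ over $\Z/p^n$.
Since $v_1$ is nilpotent, we have $I^N\subset pA^j$ for some $N$ and all $j$.
As $I$ is an invertible ideal, $A^j$ is $p$-torsion free.
For $p^r\ge N$, the ideal $\varphi^r(I)A^j$ is contained in $(p)$.
It is locally generated by a distinguished element, so it equals $(p)$.
Thus $\varphi^r$ is given on $\Spf A^\bullet$ by the cosimplicial prism $(A^\bullet,p)$, which lies over $\F_p$.
Consequently $\varphi^r$ factors through $\F_p^\Delta=\Spf\Z_p$, the final $p$-adic formal stack.
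Both pro-stacks are therefore final, and $\Z/p^n\to\F_p$ is a $\varphi$-equivalence.

By two out of three, $\Z/p^n\to\Z/p^n\otimes_\Z\F_p$ is a $\varphi$-equivalence, the tensor product being derived.
By cobase change, so are $R\to R\otimes_\Z\F_p$ and $R_0\to R_0\otimes_\Z\F_p$.
This reduces the lemma to the case of $\F_p$-algebras.
\end{proof}

\begin{proposition}\label{prop:R}
Hypothesis \textup{(R)} holds.
\end{proposition}
\begin{proof}
Let $R\to R_0$ define a thickening in $\Sch$, and let $F$ be perfect on $R^\Syn$.
We first reduce to truncated rings.
The map $R\to\tau_{\le m}R$ is built from cobase changes of $\LSym(\Z[j])\to\Z$ with $j>m$.
Such a map induces the zero section of $\Omega^j\GG$.
Its ideal is $(j-1)$-connective, because $\Omega\GG$ is affine over $\cX$.
By Lemma \ref{lem:coef}, the fiber of $\Gamma(R,F)\to\Gamma(\tau_{\le m}R,F)$ becomes arbitrarily connective as $m$ grows.
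The same holds for $R_0$.
So we may assume that both rings are truncated.

Call a map an \textit{isogeny} if its fiber is killed by a power of $p$.
We claim that, for $G$ perfect on $R^\Nyg$, the map
\[
	j_\dR^*\colon\Gamma(R^\Nyg,G)\to\Gamma(R^\Delta,j_\dR^*G)
\]
is an isogeny.
Its target is the $p$-completed colimit of the complexes $\Gamma(R^\Nyg,G\otimes\cL^m)$ along $t$.
The successive cofibers are $\Gamma(R^\Nyg_{t=0},G\otimes\cL^m)$.
Compute them with the cover of \ref{p:syn}.
They are $R$-modules, hence killed by $p^n$.
They vanish for large $m$, since a perfect graded module over a non-negatively graded ring vanishes in low weights, with a bound that is preserved by base change.
This proves the claim.

Let $F_\Delta=j_\dR^*F\simeq j_\HT^*F$.
Applying the claim to $\underline{\mathrm{Hom}}(\pi^*F_\Delta,F)$ gives a map $\sigma\colon\pi^*F_\Delta\to F$ on $R^\Nyg$ with $j_\dR^*\sigma=p^c$ for some $c$.
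Let $K_\Syn$, $K_\Nyg$ and $K_\Delta$ be the relative cohomologies of $R\to R_0$ with coefficients in $F$ on the three stacks.
Then
\[
	K_\Syn=\fib(j_\dR^*-j_\HT^*\colon K_\Nyg\to K_\Delta).
\]
The map $s=\sigma\circ\pi^*\colon K_\Delta\to K_\Nyg$ satisfies $j_\dR^*s=p^c$, so it is an isogeny by the claim.
The endomorphism $\psi=j_\HT^*s$ of $K_\Delta$ is pullback along $\varphi$, followed by a map of coefficients $\varphi^*F_\Delta\to F_\Delta$.
So $\psi^r$ factors through pullback along $\varphi^r$, which is zero on relative cohomology for large $r$ by Lemma \ref{lem:frob}.
Hence $(j_\dR^*-j_\HT^*)s=p^c-\psi$ is invertible after inverting $p$, and $K_\Syn[1/p]=0$.
\end{proof}

\section{Applications to motives}\label{App}

We assemble the preceding sections, and then construct formal families and canonical lifts of motives.

\subsection{Descent and deformation}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm3}]
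The assertions are Zariski local on $S$.
In setting $(0)$ we take $B=S$ affine and $A=\one$.
The hypotheses of Theorem \ref{thm:glue} were verified in Section \ref{Zero}.
In setting $(p)$ we take $B=\Spec W_n(\kappa)$ and $A=\HZ$.
They hold by Propositions \ref{prop:G} and \ref{prop:R} and Lemma \ref{lem:T}.
Theorem \ref{thm:glue} gives the cartesian square of Theorem \ref{thm3}, and the case $Y=\emptyset$ is Theorem \ref{thm1}.

For the last formula, apply $\mathrm{Map}(\Delta^m,-)$ to $\rho\colon\cC^\dual\to\cG^\dual$.
The fibers of the resulting map of presheaves of anima satisfy Nisnevich descent and abstract blowup excision, so they are cdh sheaves.
Since sheafification is left exact, such a map is the pullback of its sheafification.
\end{proof}

\begin{corollary}\label{cor:formal}
Let $S_0\to S_1\to\cdots$ be nilpotent thickenings, each in setting $(0)$ or $(p)$.
\begin{enumerate}
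\item Let $M_0\in\cC(S_0)^\dual$.
Every compatible system of lifts $F_m\in\cG(S_m)^\dual$ of $\rho M_0$ is the realization of a unique compatible system of lifts $M_m$ of $M_0$.
\item Let $X$ and $X'$ be smooth and projective over $S_m$.
An equivalence between their motives in $\cC(S_0)$ lifts to $\cC(S_m)$ if and only if its realization lifts to $\cG(S_m)$.
\end{enumerate}
\end{corollary}
\begin{proof}
These are Theorem \ref{thm1} on objects and on equivalences.
\end{proof}

For instance, take a Griffiths transverse filtered flat bundle on a smooth $\overline\Q$-variety.
If its fiber at one closed point is the realization of a dualizable motivic spectrum, then so is its restriction to every infinitesimal neighborhood of that point.
Likewise, a perfect $F$-gauge over $\Spf W(\kappa)$ whose special fiber is motivic is motivic over every $W_n(\kappa)$.

\subsection{Canonical lifts}

\begin{p}[Ordinary motives]
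Let $\kappa$ be algebraically closed.
On smooth $\kappa$-schemes, $\Z(q)^\mot$ is classical motivic cohomology \cite{EM}, which locally lies in degrees $\le q$.
By \ref{p:EM}(b), the levelwise pullback of $\HZ$ to $\kappa$ is therefore Voevodsky's spectrum.
In particular, homotopy classes of maps in $\cC(\kappa)$ between motives of smooth projective varieties are Chow correspondences.
We call $M\in\cC(\kappa)^\dual$ \textit{ordinary} if $\rho M$ is a finite sum $\bigoplus_iV_i\otimes\cO\{-i\}$ with $V_i$ a perfect complex over $\Z_p$.
\end{p}

\begin{proposition}\label{prop:can}
On the full subcategory of ordinary motives, the restriction functor
\[
	\lim_n\cC(W_n(\kappa))^\dual\to\cC(\kappa)^\dual
\]
has a canonical exact symmetric monoidal section.
\end{proposition}
\begin{proof}
We have $\Z_p(0)(\kappa)=\Z_p$ and $\Z_p(q)(\kappa)=0$ for $q\ne0$.
So the symmetric monoidal functor $(V_i)\mapsto\bigoplus V_i\otimes\cO\{-i\}$, from finitely supported graded perfect complexes to $D(\kappa^\Syn)$, is fully faithful.
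The same formula factors it through $D(W_n(\kappa)^\Syn)^\dual$, compatibly in $n$.
This lifts the realizations of ordinary motives functorially.
Theorem \ref{thm1} then lifts the motives.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By Proposition \ref{prop:can}, it suffices to show that the motive of an ordinary smooth projective variety $X$ is ordinary.
Put $V_i=\Z_p(i)(X)$ and consider the tautological map
\[
	\bigoplus_{i=0}^{\dim X}V_i\otimes\cO\{-i\}\to\cH(X/\kappa).
\]
At the point $u=t=0$ of $\kappa^\Nyg$ it is, up to Frobenius twist, the sum of the natural maps
\[
	\Gamma_{\text{\'et}}(X,\Omega^i_{\log})[-i]\otimes_{\F_p}\kappa\to\Gamma(X,\Omega^i)[-i].
\]
These are equivalences because $X$ is ordinary \cite[Proposition 7.3]{BK}.
In particular $V_i/p$ is perfect, and hence so is the $p$-complete complex $V_i$.
The cofiber of the tautological map is thus perfect.
Its support is a closed $\GG_m$-stable subset of $\Spec\kappa[u,t]/(ut)$ which misses the origin, so it is empty.
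Hence the map is an equivalence, and dualizing shows that the motive of $X$ is ordinary.
\end{proof}

\end{document}
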